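\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\DD}{\mathscr D}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Spectral Curves of Non-bipartite Dimers]
{Gluing Formula for Kasteleyn Determinants and Spectral Curves of
Non-bipartite Dimer Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{82B20; 82B23; 05C70}

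\begin{abstract}
We classify the intersections of the spectral curve of a periodic planar dimer
model with the unit torus. Unless the model is one-dimensional or becomes bipartite
after contracting finite subgraphs, there is at most one intersection point, and it
is a real positive node. This establishes the condition conjectured by Kenyon, Sun
and Wilson and identifies its exceptions. The proof combines a discrete gluing
formula for determinants and signatures with a minimum principle for zero modes of
the Kasteleyn operator. As a consequence, a periodic planar Ising model with
couplings of arbitrary signs has finitely many critical temperatures, and its free
energy has a logarithmic singularity at each of them.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\subsection{Spectral curves of periodic dimer models}
The dimer model on a planar graph was solved by Kasteleyn \cite{Kas}. On a periodic
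graph its large scale behaviour is governed by the zeros on the unit torus of a
Laurent polynomial $P(z,w)$, the characteristic polynomial. For bipartite graphs
these zeros were classified by Kenyon, Okounkov and Sheffield \cite{KOS,KeOk}, who
showed that the spectral curve is a Harnack curve.

For non-bipartite graphs the classification has been carried out for the Fisher
graphs of ferromagnetic Ising models. This is the work of Boutillier and de
Tili\`ere \cite{BoTi} in the critical isoradial case, of Li \cite{Li12,Li14} on the
square lattice, and of Cimasoni and Duminil-Copin \cite{CiDu} on all periodic graphs.
The last of these rests on a correspondence with a bipartite model, whose weights
are no longer positive if the couplings are frustrated. Kenyon, Sun and Wilson
\cite{KSW} computed the finite-size corrections of general non-bipartite dimer models
on tori, conditionally on the conjecture that the zeros of $P$ on the unit torus are
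positive nodes. As far as we know, it was not known in general that these zeros are
isolated.

In this paper we obtain the classification for all periodic plane graphs with
positive weights. We use Schur's formula, which for Laplacians is the discrete gluing principle of Reshetikhin and
Vertman \cite{ReVe}, a combinatorial form of the formula of Burghelea, Friedlander
and Kappeler \cite{BFK}: a determinant is the product of its Dirichlet part and the
determinant of a Dirichlet-to-Neumann operator on the cut. We apply it to the
Kasteleyn operator, keeping track of signatures as well. Cutting a torus into a
cylinder, where Kasteleyn's theorem applies, forces the signature to vanish. From
this we deduce that every zero of $P$ other than a single real node produces a zero
mode with no net flux. A minimum principle shows that such a mode exists only if the
graph has a hidden bipartite structure. A second application of the gluing formula
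then makes this structure explicit.

\subsection{Zeros on the unit torus}\label{setup}
Consider a connected, locally finite plane graph $G=(V,E)$ without loops, invariant
under the translations $\Z^2$, with finite quotient. Let $\nu:E\to(0,\infty)$ be
periodic weights. We assume throughout that $G/\Z^2$ has a perfect matching. Let
$K(z,w)$ be the Kasteleyn matrix, recalled in \S\ref{kasteleyn}, and put
\[
P(z,w)=\det K(z,w),\qquad \T^2=\{|z|=|w|=1\}.
\]
A point of $\T^2$ is \emph{real} if it lies in $\{\pm1\}^2$. A zero $(z,w)\in\T^2$
of $P$ is a \emph{positive node} if $P(ze^{it_1},we^{it_2})=q(t)+O(|t|^3)$ with a
positive definite quadratic form $q$.

By a \emph{periodic matching} we mean a perfect matching of $G$ invariant under some
subgroup of finite index in $\Z^2$. We call $G$ \emph{reduced} if every edge lies in
a periodic matching. This is a normalization: for any $G$, either $P$ depends on a
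single monomial $z^aw^b$, or it is a positive multiple of the characteristic
polynomial of a reduced subgraph (Proposition \ref{reduction}).

\begin{defn}\label{essbip}
A reduced graph $G$ is \emph{essentially bipartite} if there are a subgroup
$\Lambda\subset\Z^2$ of finite index and a non-empty $\Lambda$-invariant set
$B\subset V$ such that all components of $G-B$ are finite of odd order, and these
components form exactly $|B/\Lambda|$ orbits under $\Lambda$.
\end{defn}

This property does not depend on the weights. We write $P_\Lambda$ for the
characteristic polynomial computed with the period lattice $\Lambda$. In
\S\ref{nodes} we prove the following theorem.

\begin{thm}\label{main1}
Let $G$ be reduced. Then $P$ is non-negative on $\T^2$ and has at most two zeros
there. Moreover:
\begin{enumerate}
\item If $G$ is not essentially bipartite, then $P$ has at most one zero on $\T^2$.
Such a zero is real, it is a positive node, and the kernel of the Kasteleyn matrix
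at this point has dimension two.
\item If $G$ is essentially bipartite, then for some $\Lambda$ of finite index and
some $c>0$
\[
P_\Lambda(z,w)=c\,Q(z,w)\,Q(z^{-1},w^{-1}),
\]
where $Q$ is the characteristic polynomial of a bipartite plane graph with positive
weights, obtained from $G$ by contracting finite subgraphs.
\end{enumerate}
\end{thm}

Thus the condition of \cite{KSW} holds for all weights on every reduced graph which is not
essentially bipartite, and the remaining graphs are covered by the bipartite theory.
The second case cannot be omitted. Replace each black vertex of the hexagonal
lattice by a triangle with unit weights. The result is not bipartite, but up to
signs of $z$ and $w$ it has $P=|a+bz+cw|^2$ on $\T^2$, where $a,b,c$ are the weights
of the original edges. This polynomial has non-real zeros for $a=b=c$ and a
degenerate zero for $a=b+c$.

\subsection{Free energy of dimers and of frustrated Ising models}
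Let $Z_n(\nu)$ be the dimer partition function of $G/n\Z^2$. At a real point $\chi$
the matrix $K(\chi)$ is real and skew-symmetric, and we write
$p_\chi(\nu)=\Pf K(\chi)$. In \S\ref{free} we describe the phase diagram.

\begin{thm}\label{main2}
Let $G$ be reduced and not essentially bipartite. The four sets $\{p_\chi=0\}$ are
pairwise disjoint smooth hypersurfaces, possibly empty, in the space of positive
weights. The free energy $F=\lim n^{-2}\log Z_n$ is real analytic outside their
union. Near a point of $\{p_\chi=0\}$,
\[
F=F_0-c\,p_\chi^2\log|p_\chi|
\]
with real analytic functions $F_0$ and $c>0$.
\end{thm}

Now let $\mathcal G$ be a simple $\Z^2$-periodic plane graph with periodic couplings
$J_e\in\R$ of arbitrary signs. Let $f(\beta)$ be the limit of
$n^{-2}\log\sum_\sigma\exp(\beta\sum J_{uv}\sigma_u\sigma_v)$, where the sum is over
the spin configurations on $\mathcal G/n\Z^2$. A frustrated model may have several
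critical temperatures \cite{VLO}. All of them turn out to be of the same kind.

\begin{cor}\label{main3}
The function $f$ is real analytic outside a finite set. Near each point $\beta_c$ of
this set there are an integer $k\ge1$ and real analytic functions $f_0$ and $c>0$
with
\[
f(\beta)=f_0(\beta)-c(\beta)\,(\beta-\beta_c)^{2k}\log|\beta-\beta_c|.
\]
\end{cor}

The case $k=1$ is Onsager's singularity. It occurs exactly when the temperature
line crosses the critical hypersurface transversally.

In \S\ref{kasteleyn} we recall the facts on Kasteleyn operators and matchings which
are needed later. The gluing formula and the vanishing of the signature are the
subject of \S\ref{gluing}. In \S\ref{minimum} we establish the minimum principle.
These are combined in \S\ref{nodes} to prove Theorem \ref{main1}, and \S\ref{free}
treats the free energy. We end with some questions which remain open.

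\tableofcontents

\section{Kasteleyn operators on periodic plane graphs}\label{kasteleyn}

Apart from three elementary lemmas, this section is a summary of known results.

\subsection{Kasteleyn orientations}
The faces of $G$ are bounded open discs. An orientation of the edges is a
\emph{Kasteleyn orientation} if every face lies to the right of an odd number of
edges. Reversing all edges at a vertex preserves this property. Since $G/\Z^2$ has
an even number of vertices, a periodic Kasteleyn orientation exists \cite{CiRe}, and
we fix one. Write $e^-$ and $e^+$ for the tail and the head of $e$. The Kasteleyn
operator is
\[
(K\psi)(v)=\sum_{e^-=v}\nu(e)\psi(e^+)-\sum_{e^+=v}\nu(e)\psi(e^-).
\]
We identify $(z,w)\in\T^2$ with the character $\chi(m)=z^{m_1}w^{m_2}$ of $\Z^2$.
Then $K(\chi)$ is the restriction of $K$ to the functions with
$\xi(v+m)=\chi(m)\xi(v)$. It is a skew-Hermitian matrix of even order, and
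$P(\chi^{-1})=P(\chi)$. For a subgroup $\Lambda$ of finite index, the Kasteleyn
matrix at a character $\chi'$ of $\Lambda$ is the direct sum of the $K(\chi)$ with
$\chi|_\Lambda=\chi'$. In particular
\begin{equation}\label{product}
P_\Lambda(\chi')=\prod_{\chi|_\Lambda=\chi'}P(\chi).
\end{equation}

For a finite union $U$ of vertices, open edges and open faces, let $\eu(U)$ be the
number of vertices minus the number of edges plus the number of faces. This is the
Euler characteristic if $U$ is open or compact.

\begin{lem}\label{parity}
Let $U$ be such a union in the plane or in a quotient of it by translations, and
assume $U$ is open. Let $n(U)$ be the number of vertices in $U$, and let $r(U)$ be
the number of edges outside $U$ whose right face lies in $U$. Then
$n(U)+r(U)\equiv\eu(U)\pmod 2$.
\end{lem}

\begin{proof}
Count the edges whose right face lies in $U$. Their number is $r(U)$ plus the number
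of edges in $U$. By the Kasteleyn condition it is congruent to the number of faces
in $U$.
\end{proof}

\subsection{Pfaffians and Harnack curves}
An even cycle is \emph{oddly oriented} if an odd number of its edges point in a
given direction along it. We use two classical facts, see \cite{Kas},
\cite[Chapter 8]{LoPl} and \cite{CiRe}.

\begin{itemize}
\item[(K1)] In a finite oriented graph, two perfect matchings enter the Pfaffian
with the same sign if all cycles of their symmetric difference are oddly oriented.
In a finite connected plane graph whose bounded faces satisfy the Kasteleyn
condition, all perfect matchings enter with the same sign.
\item[(K2)] Sort the perfect matchings of $G/\Z^2$ by the class in
$H_1(\R^2/\Z^2;\Z/2)$ of their symmetric difference with a fixed matching. Let
$Z^1,\dots,Z^4$ be the total weights of the classes and $Z$ their sum. Up to order
and signs, the four Pfaffians $p_\chi$ are the numbers $Z-2Z^j$.
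\end{itemize}

For a bipartite graph, the characteristic polynomial $Q$ is the determinant of the
block of $K(z,w)$ between the two colour classes. The curve $Q=0$ is a possibly
singular Harnack curve \cite{KOS,KeOk}. By \cite{MiRu} this has the following
consequence.

\begin{thm}\label{harnack}
Assume that the Newton polygon of $Q$ has interior points. Then the zeros of $Q$ on
$\T^2$ are either absent, or a conjugate pair of simple zeros, or a single real zero
of order at most two.
\end{thm}

\subsection{Components and barriers}

\begin{lem}\label{components}
For a $\Z^2$-invariant subgraph of $G$ one of the following holds. Either one
component is $\Z^2$-invariant and all others are finite, or the stabilizers of all
components lie in a common line.
\end{lem}

\begin{proof}
An infinite component has a non-trivial stabilizer. If $m\neq0$ stabilizes a
component, that component contains a curve invariant under $m$. Two such curves with
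non-parallel periods intersect. So distinct components cannot have non-parallel
periods, and the claim follows.
\end{proof}

The next lemma is the periodic form of the counting argument behind Tutte's
condition, see \cite[Chapter 3]{LoPl}.

\begin{lem}\label{barrier}
Let $G$ be reduced and let $\Lambda\subset\Z^2$ be any subgroup. Let $B\subset V$ be
$\Lambda$-invariant with $B/\Lambda$ finite. Let $\DD$ be a $\Lambda$-invariant
family of disjoint finite subsets of $V\setminus B$ of odd size, such that every edge
leaving a member of $\DD$ ends in $B$. Then
\[
|\DD/\Lambda|\le|B/\Lambda|.
\]
Suppose that equality holds and $B\neq\varnothing$. Then $\Lambda$ has finite index,
no edge joins two vertices of $B$, the members of $\DD$ are the components of $G-B$,
and every periodic matching has exactly one edge leaving each of them. In particular
$G$ is essentially bipartite.
\end{lem}

\begin{proof}
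Let $M$ be a periodic matching. Passing to a subgroup of finite index in $\Lambda$
multiplies both counts by the index, so we may assume that $\Lambda$ preserves $M$.
At least one edge of $M$ leaves each member of $\DD$, and each vertex of $B$ lies on
just one edge of $M$. This gives the inequality.

In the case of equality, $M$ pairs the vertices of $B$ bijectively with the members
of $\DD$. Every edge lies in some $M$, so every edge at $B$ ends in a member of
$\DD$. Since $G$ is connected, $B$ and the members of $\DD$ cover $V$, and hence
$\Lambda$ has finite index. The same argument applies to the family of odd
components of the members of $\DD$. It shows that each member has one odd component
and no even one.
\end{proof}

\section{Gluing formula and the signature of Kasteleyn operators}\label{gluing}

\subsection{The Dirichlet-to-Neumann operator}
Let $A$ be an operator on a finite dimensional Hermitian space $W=W_0\oplus W_1$,
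where the sum is orthogonal. We think of $W_0$ as the interior and of $W_1$ as the
cut. Assume that the Dirichlet operator $A_0$, the compression of $A$ to $W_0$, is
invertible. For $\eta\in W_1$ let $\mathscr P\eta$ be the unique vector in $\eta+W_0$
with $A\mathscr P\eta\in W_1$. The Dirichlet-to-Neumann operator is
$R=A\mathscr P:W_1\to W_1$. For a Hermitian operator, $\sig$ denotes the number of
positive minus the number of negative eigenvalues.

\begin{prop}\label{glue}
We have $\det A=\det A_0\cdot\det R$ and $\dim\ker A=\dim\ker R$. If $A$ is
Hermitian, then $\sig A=\sig A_0+\sig R$.
\end{prop}

\begin{proof}
The map $S(\phi+\eta)=\phi+\mathscr P\eta$ is unipotent, and $AS$ is block
triangular with diagonal blocks $A_0$ and $R$. If $A$ is Hermitian, then
$S^*AS=A_0\oplus R$.
\end{proof}

For discrete Laplacians the first identity is the gluing formula of \cite{ReVe}. In
matrix terms the proposition goes back to Schur and Haynsworth \cite{Hay}.

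\subsection{Cutting a torus into a cylinder}
Put $A(\chi)=iK(\chi)$. This is a Hermitian matrix. Fix a $\Z^2$-invariant perfect
matching $M$. Choose one edge from each orbit in $M$ and let $V_0$ be the set of
their endpoints. Then $V_0$ is a fundamental set of vertices.

Let $(a,b)$ be any basis of $\Z^2$. The $l$-th \emph{column} is the set
$V_0+\Z a+lb$. For $|z|=1$ let $A_L(z)$ be the compression of $iK$ to the functions
which are supported in the columns $0,\dots,L-1$ and satisfy $\xi(v+a)=z\xi(v)$.

\begin{lem}\label{cylinder}
There is a dense subset $\Sigma$ of the unit circle such that $A_L(z)$ is invertible
and has signature zero for all $z\in\Sigma$ and all $L$.
\end{lem}

\begin{proof}
Consider the graph $G/\Z na$ on the infinite cylinder, with $n$ large. A
contractible $M$-alternating cycle encloses an even number of vertices, since these
are matched among themselves. By Lemma \ref{parity} it is oddly oriented.

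Two disjoint non-contractible $M$-alternating cycles bound an annulus, which
likewise contains an even number of vertices. By Lemma \ref{parity}, either both are
oddly oriented or neither is. The same is true of two intersecting cycles, as we see
by comparing both with a distant translate of one of them. Imposing the antiperiodic
boundary condition around the cylinder changes the parity of every non-contractible
cycle and of no contractible one. So there is a sign $\epsilon_n$ such that, with the
boundary condition $\xi(v+na)=\epsilon_n\xi(v)$, all $M$-alternating cycles are oddly
oriented.

The matching $M$ restricts to a perfect matching of the columns $0,\dots,L-1$. By
(K1), the product of $|\det A_L(z)|$ over $z^n=\epsilon_n$ is the square of the
partition function of this finite cylinder. It is therefore positive, and it stays
positive when all weights outside $M$ are multiplied by $t\in[0,1]$. Hence for
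$z^n=\epsilon_n$ the signature of $A_L(z)$ does not depend on $t$. At $t=0$ the
matrix is a sum of $2\times2$ blocks with zero diagonal, so the signature is zero.
Let $\Sigma$ consist of the solutions of $z^n=\epsilon_n$ for all large $n$.
\end{proof}

\begin{thm}\label{signature}
The polynomial $P$ is not identically zero, and $\sig A(\chi)=0$ at every
$\chi\in\T^2$ with $P(\chi)\neq0$. In particular $P\ge0$ on $\T^2$.
\end{thm}

\begin{proof}
Use the coordinates $z=\chi(a)$, $w=\chi(b)$ and write $s(z,w)=\sig A(\chi)$. Choose
$r$ such that the ends of any edge lie at most $r$ columns apart. Let $z\in\Sigma$
and $\ell=L+r$. The operator $iK$ on functions with $\xi(v+a)=z\xi(v)$ and
$\xi(v+\ell b)=\xi(v)$ is the direct sum of the $A(z,w)$ with $w^\ell=1$. Take $r$
consecutive columns as the cut. The Dirichlet operator is then $A_L(z)$, and the
Dirichlet-to-Neumann operator has order $r|V_0|$, whatever the value of $L$.
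Proposition \ref{glue} and Lemma \ref{cylinder} give
\[
\sum_{w^\ell=1}\dim\ker A(z,w)\le r|V_0|,\qquad
\Big|\sum_{w^\ell=1}s(z,w)\Big|\le r|V_0|.
\]
By the first bound $P(z,\cdot)\not\equiv0$, so $s(z,\cdot)$ has finitely many jumps.
Dividing the second bound by $\ell$ and letting $\ell\to\infty$, we find that
$s(z,\cdot)$ has mean zero on the circle.

This mean is continuous in $z$ wherever $P(z,\cdot)\not\equiv0$, which excludes only
finitely many $z$. Since $\Sigma$ is dense, the mean vanishes for almost all $z$.
Consequently the Fourier coefficients of $\sig A(\chi)$ vanish on $\Z a$. The
primitive vector $a$ was arbitrary, so $\sig A=0$ almost everywhere. The signature is
locally constant where $P\neq0$, and therefore vanishes there. At such a point half
of the eigenvalues of $A$ are negative, whence $P=\det(-iA)=|\det A|$.
\end{proof}

The non-negativity of $P$ is not new, cf.\ \cite{KSW}. It is the vanishing of the
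signature that we need.

\subsection{The flux of a zero mode}\label{flux}
A \emph{flow} is a function $j$ on the oriented edges with zero divergence at every
vertex. It has a \emph{potential} $H$ on the faces, unique up to a constant, with
\[
H(\text{right of }e)-H(\text{left of }e)=j(e).
\]
If $e^\pm\in V_0+m^\pm$, put $m(e)=m^+-m^-$. A periodic flow has the homology class
$\sum_{e\in E/\Z^2}j(e)m(e)\in\R^2$, and its potential is periodic if this class is
zero.

Let $\xi\in N=\ker K(\chi)$. Multiplying $K\xi=0$ by $\overline\xi$ shows that
$\nu(e)\re\big(\overline{\xi(e^-)}\xi(e^+)\big)$ is a periodic flow. Its class
\[
\Phi(\xi)=\sum_{e\in E/\Z^2}\nu(e)\re\big(\overline{\xi(e^-)}\,\xi(e^+)\big)\,m(e)
\]
is the \emph{flux} of $\xi$. For each $t\in\R^2$ the product $t\cdot\Phi$ is a
Hermitian form on $N$.

Let $\chi_t(m)=\chi(m)e^{it\cdot m}$. The entries of $A(\chi_t)$ are
$i\sum_mK(u,v+m)\chi_t(m)$ with $u,v\in V_0$. Differentiating, we see that the part
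of $\langle\xi,A(\chi_t)\xi\rangle$ linear in $t$ is $-2\,t\cdot\Phi(\xi)$. Apply
Proposition \ref{glue} to $A(\chi_t)$ with $W_0=N^\perp$ and $W_1=N$. For small $t$
the operator $A_0(t)$ is invertible and the off-diagonal blocks are $O(|t|)$. Hence
\begin{equation}\label{local}
R(t)=-2\,t\cdot\Phi+O(|t|^2),\qquad P(\chi_t)=\pm\det A_0(t)\,\det R(t).
\end{equation}

\begin{cor}\label{indefinite}
If $N\neq0$, then none of the forms $t\cdot\Phi$ is definite on $N$.
\end{cor}

\begin{proof}
Otherwise $R(\varepsilon t)$ and $R(-\varepsilon t)$ are definite of opposite signs
for small $\varepsilon$. Then $P$ is non-zero at $\chi_{\pm\varepsilon t}$, and the
signatures of $A$ at these two points differ by $2\dim N$. This contradicts Theorem
\ref{signature}.
\end{proof}

\section{Minimum principle for zero modes}\label{minimum}

Let $\psi:V\to\R$ be a non-zero solution of $K\psi=0$. Then
$j(e)=\nu(e)\psi(e^-)\psi(e^+)$ is a flow, and we denote its potential by $H$. This
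function is modelled on Smirnov's primitive of the square of the Ising fermion
\cite{Smi}, for which a maximum principle is known, see \cite{Che}.

On a general graph only one half of that principle survives. If $\psi$ has no zeros,
then the directions of the flow form a Kasteleyn orientation. Every face then lies to
the right of some edge, and so $H$ has no local minimum. If $\psi$ has zeros, $H$ can
attain a minimum, but this imposes a strong condition on $G$. We derive it by
counting corners with Euler's formula, in the manner of \cite{GGT}.

\subsection{The set where the minimum is attained}
Let $S$ be the support of $\psi$ and let $G[S]$ be the induced subgraph, viewed as a
closed subset of the plane. The flow vanishes outside $G[S]$. So $H$ is constant on
each component of $\R^2\setminus G[S]$. We call these components \emph{plateaus}.

\begin{thm}\label{minprinciple}
Let $G$ be reduced. Assume that $H$ attains its minimum on a plateau $\Omega$. Assume
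also that some subgroup $\Lambda\subset\Z^2$ preserves $S$ and $\Omega$ and has
finitely many orbits on the faces in $\Omega$. Then $G$ is essentially bipartite.
\end{thm}

\begin{proof}
Reverse the edges at each vertex where $\psi<0$, and replace $\psi$ by $|\psi|$. The
new orientation is Kasteleyn, though perhaps not periodic, and neither the equation
$K\psi=0$ nor the function $H$ changes. Now $j>0$ on all edges of $G[S]$. Since $H$ is
minimal on $\Omega$,
\begin{equation}\label{left}
\text{no edge of $G[S]$ has its right face in $\Omega$.}
\end{equation}
Let $B$ be the set of vertices in $\Omega$ which have a neighbour in $S$, and let
$E_B$ be the set of edges between $B$ and $S$. We shall produce a family $\DD$ for
Lemma \ref{barrier}.

\emph{Islands.} An island is a bounded component of $\R^2\setminus\Omega$. It is a
compact connected subcomplex with connected complement, so its Euler characteristic
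is $1$. By \eqref{left}, the right face of every edge of an island belongs to the
island. The Kasteleyn condition then shows that its numbers of edges and faces have
the same parity. Hence an island has an odd number of vertices. An edge leaving an
island starts in $S$ and runs inside $\Omega$, so it ends in $B$.

\emph{Discs.} Remove the vertices $B$ and the edges $E_B$ from $\Omega$. We call the
bounded simply connected components of the remainder \emph{discs}. A disc is even or
odd according to the number of vertices in it. These vertices have no neighbours in
$S$, so an edge leaving the vertex set of a disc ends in $B$. Let $\DD$ consist of the
vertex sets of the islands and of the odd discs.

\emph{Corners.} Let $b\in B$ lie on $d(b)$ edges of $E_B$. They divide a
neighbourhood of $b$ into $d(b)$ corners. A corner is \emph{pure} if its two edges
both point towards $b$ or both point away from $b$. Since $(K\psi)(b)=0$ and
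$\psi>0$ on $S$, both directions occur at $b$. So at most $d(b)-2$ corners at $b$ are
pure.

A pure corner lies to the right of exactly one of its two edges. Any other corner
lies to the right of both or of neither. By \eqref{left}, for a disc $U$ only edges
of $E_B$ contribute to $r(U)$. Thus $r(U)$ has the parity of the number of pure
corners in $U$. By Lemma \ref{parity}, every even disc contains a pure corner.

Different discs contain different corners. The discs form finitely many orbits, so
their diameters are bounded. We count over the translates of a fundamental domain by
a large box in $\Lambda$ and divide by the size of the box. In the limit,
\begin{equation}\label{even}
\#\{\text{orbits of even discs}\}\le|E_B/\Lambda|-2|B/\Lambda|.
\end{equation}

\emph{Euler's formula.} Let $\widehat\Omega$ be the union of $\Omega$ and all
islands. It is open, connected and simply connected, and $\Lambda$ acts freely on it.
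Therefore $\delta=\eu(\widehat\Omega/\Lambda)$ equals $1$ if $\Lambda=0$ and $0$
otherwise. Decompose $\widehat\Omega/\Lambda$ into the islands, the vertices of $B$,
the edges of $E_B$ and the remaining open components. Each of the latter is either
the image of a disc or has non-positive Euler characteristic. Hence
\[
\delta\le|\DD/\Lambda|+\#\{\text{orbits of even discs}\}+|B/\Lambda|-|E_B/\Lambda|.
\]
Together with \eqref{even} this gives
\[
|\DD/\Lambda|\ge|B/\Lambda|+\delta.
\]

By Lemma \ref{barrier} we have $\delta=0$ and $|\DD/\Lambda|=|B/\Lambda|$. If $B$ were
empty, then by connectedness of $G$ the plateau $\Omega$ would contain no vertex. It
would be a single face, which forces $\Lambda=0$ and $\delta=1$. So
$B\neq\varnothing$, and the case of equality in Lemma \ref{barrier} applies.
\end{proof}

\subsection{Zero modes without flux}
A zero mode at an irrational point of $\T^2$ is not periodic. Nevertheless it always
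has a real part which satisfies the assumptions of Theorem \ref{minprinciple},
provided that its flux vanishes.

\begin{cor}\label{noflux}
Let $G$ be reduced, and let $\xi\in\ker K(\chi)$ be non-zero with $\Phi(\xi)=0$.
Assume that either $\chi$ is not real, or $\chi$ and $\xi$ are both real. Then $G$ is
essentially bipartite.
\end{cor}

\begin{proof}
Note first the following. Suppose a subgroup $\Lambda_0$ preserves $S$, and the faces
of a plateau $\Omega$ lie in finitely many $\Lambda_0$-orbits. Since $\Lambda_0$
permutes the plateaus, the stabilizer $\Lambda$ of $\Omega$ in $\Lambda_0$ has
finitely many orbits on these faces.

If $\chi$ and $\xi$ are real, take $\psi=\xi$. Then $S$ and $H$ are periodic, and
Theorem \ref{minprinciple} applies with $\Lambda_0=\Z^2$.

Now let $\chi^2\neq1$, and consider the non-zero solutions
$\psi_\varphi=\re(e^{i\varphi}\xi)$. Their flows are
\[
\tfrac12\nu(e)\re\big(\overline{\xi(e^-)}\xi(e^+)\big)
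+\re\Big(e^{2i\varphi}\,\tfrac12\nu(e)\xi(e^-)\xi(e^+)\Big).
\]
The first term has a periodic potential $h$, because $\Phi(\xi)=0$. A potential $g$
of the complex flow $\frac12\nu(e)\xi(e^-)\xi(e^+)$ satisfies
$g(f+m)=\chi(m)^2g(f)+\gamma(m)$ with constants $\gamma(m)$. Choose $m_0$ with
$\chi(m_0)^2\neq1$ and add a constant to $g$ so that $\gamma(m_0)=0$. Since
translations commute, this makes all $\gamma(m)$ vanish. The potential of
$\psi_\varphi$ is
\[
H_\varphi=h+\re(e^{2i\varphi}g)\ \ge\ \mu:=\min\,(h-|g|).
\]

Suppose that some face $f$ has $g(f)=0$ and $h(f)=\mu$. For all but countably many
$\varphi$ the support of $\psi_\varphi$ is the support of $\xi$, which is periodic.
Take such a $\varphi$, the plateau containing $f$, and $\Lambda_0=\Z^2$.

Otherwise choose $\varphi$ so that $H_\varphi$ takes the value $\mu$, and let
$\Lambda_0=\ker\chi^2$. Translations in $\Lambda_0$ multiply $\psi_\varphi$ by
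$\pm1$, so they preserve its support. If $H_\varphi(f)=\mu$, then
$e^{2i\varphi}g(f)=-|g(f)|\neq0$. So two such faces in the same $\Z^2$-orbit differ
by an element of $\Lambda_0$. Thus the faces where the minimum is attained lie in
finitely many $\Lambda_0$-orbits. In both cases Theorem \ref{minprinciple} applies.
\end{proof}

\section{From zero modes to nodes of the spectral curve}\label{nodes}

Here we prove Theorem \ref{main1}. The inequality $P\ge0$ is part of Theorem
\ref{signature}.

\subsection{Graphs which are not essentially bipartite}\label{caseA}
We use two convexity theorems. By the Toeplitz--Hausdorff theorem, a pair of
Hermitian forms maps the unit sphere of a complex vector space onto a convex subset
of $\R^2$. By Brickman's theorem \cite{Bri}, the same holds for a pair of quadratic
forms on a real vector space of dimension at least three. In either case, if no linear
combination of the two forms is definite, then they have a common non-trivial zero.

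Let $G$ be reduced and not essentially bipartite. Suppose that $P$ vanishes at a
non-real $\chi$. By Corollary \ref{indefinite} and the Toeplitz--Hausdorff theorem,
$\ker K(\chi)$ contains a non-zero vector with zero flux. This contradicts Corollary
\ref{noflux}. So all zeros are real.

Next use the period lattice $2\Z^2$ and the trivial character. The space of real zero
modes is the direct sum of the real kernels of $K(\chi)$ at the four real points. If
its dimension were at least three, then Corollary \ref{indefinite} and Brickman's
theorem would again contradict Corollary \ref{noflux}. Each of the four kernels has
even dimension, since $K(\chi)$ is real skew-symmetric of even order. Hence $P$ has
at most one zero $\chi$, and the real kernel $N$ at this zero has dimension two.

It remains to show that
\begin{equation}\label{cone}
\det(t\cdot\Phi|_N)<0\quad\text{for all }t\neq0.
\end{equation}
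The determinant is not positive, by Corollary \ref{indefinite}. Suppose that it
vanishes, and choose $t'$ independent of $t$. If $t\cdot\Phi=0$, then a real isotropic
vector of $t'\cdot\Phi$ has zero flux, contrary to Corollary \ref{noflux}. Otherwise
$t\cdot\Phi$ is semidefinite of rank one, with a null vector $\psi$. By Corollary
\ref{noflux} we have $t'\cdot\Phi(\psi)\neq0$. Then $(t+\varepsilon t')\cdot\Phi$ is
definite for small $\varepsilon$ of a suitable sign, contrary to Corollary
\ref{indefinite}. This proves \eqref{cone}.

By \eqref{local}, the quadratic part of $P(\chi_t)$ is a non-zero multiple of
$\det(t\cdot\Phi|_N)$. It is definite by \eqref{cone}, and positive because $P\ge0$.
This proves part (1) of Theorem \ref{main1}.

\subsection{Essentially bipartite graphs}
Let $B$ and $\Lambda$ be as in Definition \ref{essbip}. We contract the components of
$G-B$, as in the tight cut reductions of matching theory, and follow the determinant
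by means of the gluing formula.

\subsubsection{The components}
By Lemma \ref{barrier}, each component $D$ of $G-B$ has a matching which misses
exactly one vertex. The Gallai--Edmonds theorem \cite[Theorem 3.2.1]{LoPl} provides a
set $X\subset D$ such that $D-X$ has $|X|+1$ odd components, all of them
\emph{factor-critical}. This means that deleting any one vertex leaves a graph with a
perfect matching. Choose these sets $\Lambda$-invariantly and add them to $B$. By
Lemma \ref{barrier}, we may thus assume that all components of $G-B$ are
factor-critical.

We claim that the bounded faces of a component $D$ are faces of $G$. Otherwise such a
face contains a non-empty finite set $Y$ of vertices, made up of $k$ vertices of $B$
and $k'$ components. Some edge joins $D$ to $Y$, and a periodic matching containing
it shows that $k=k'+1$. Some edge leaves $D$ through its unbounded face, and a
periodic matching containing that edge shows that $k=k'$. This is a contradiction.

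\subsubsection{The zero mode of a component}
The restriction $K_D$ is skew-symmetric of odd order. Its kernel contains the vector
$x_D(d)=\pm\Pf K_{D-d}$, where the signs alternate along an ordering of $D$. If $d$ is
on the outer face, join it to a new vertex in that face. Then (K1) shows that
$|x_D(d)|$ is the partition function of $D-d$, which is positive. Reverse the edges at
the vertices where $x_D<0$, doing so $\Lambda$-periodically. This does not change
$P_\Lambda$, and now $x_D>0$ on the outer boundary of $D$.

We claim that no edge $e=dd'$ of $D$ has the outer face on its right. If it does, put
a new vertex $y$ on that side and join it to $d$ and $d'$ so as to form a triangular
face. Orient the new edges as $d\to y\to d'$. The triangle lies to the right of $e$,
and to the right of both or neither of the new edges, so it satisfies the Kasteleyn
condition. But with unit weights on the new edges, expansion along $y$ gives the
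Pfaffian $\pm(x_D(d)-x_D(d'))$. The matchings through $yd$ and through $yd'$ thus enter
with opposite signs, contrary to (K1).

Contract each $D$, together with its bounded faces, to a single vertex. The result is
a $\Lambda$-periodic bipartite plane graph $G'$. By the last claim, its induced
orientation is Kasteleyn. Fix a root $d_0$ on the outer face of each $D$, periodically,
and normalize $x_D(d_0)=1$. To an edge $e$ joining $b\in B$ and $d\in D$ assign the
weight $\nu(e)x_D(d)>0$. Let $K'(\chi)$ be the square block of the Kasteleyn matrix of
$G'$ with rows indexed by $B/\Lambda$, and let $Q=\det K'$.

\subsubsection{The determinant}
Apply Proposition \ref{glue} to the Kasteleyn matrix of $G$ for the lattice $\Lambda$,
with the cut consisting of $B$ and the roots. The Dirichlet operator is the direct sum
of the $K_{D-d_0}$, and its determinant is a constant $c>0$. The operator $\mathscr P$
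sends the unit vector at $d_0$ to $x_D$. The vector $Kx_D$ vanishes at the roots, and
on $B$ it is the corresponding column of $K'$. Since $R$ is skew-Hermitian,
\[
R=\begin{pmatrix}*&K'(\chi)\\-K'(\chi)^*&0\end{pmatrix},\qquad
P_\Lambda(\chi)=c\det R=c\,|Q(\chi)|^2.
\]
This identity on $\T^2$ is equivalent to the identity of Laurent polynomials in part
(2).

It remains to count the zeros. Averaging periodic matchings gives a fractional perfect
matching of $G'/\Lambda$ which is positive on every edge. It can be perturbed by
$\pm\varepsilon$ alternately along any closed walk. The Newton polygon of $Q$ is the
projection to homology of the polytope of fractional perfect matchings, so it has
interior points. By Theorem \ref{harnack}, the orders of the zeros of $P_\Lambda$ on
the unit torus add up to at most four. By \eqref{product} the same holds for $P$. Since
$P\ge0$, each of its zeros has order at least two, so there are at most two of them.
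This completes the proof of Theorem \ref{main1}.

\subsection{Graphs which are not reduced}

\begin{prop}\label{reduction}
Let $G$ be as in \S\ref{setup}, and delete all edges which lie in no periodic matching.
Either $P$ is a Laurent polynomial in a single monomial, or the remaining graph has
exactly one infinite component $G^\circ$, this component is reduced, and $P$ is a
positive multiple of its characteristic polynomial.
\end{prop}

\begin{proof}
Expand $\det K(z,w)$ as a sum over the covers of $G/\Z^2$ by disjoint directed cycles
and doubled edges. Reversing a contractible odd cycle changes the sign of a term, so the
terms containing such a cycle cancel. A non-contractible cycle has a primitive homology
class, so its lifts to $G/2\Z^2$ have even length. Each remaining term therefore lifts
to a union of two perfect matchings of $G/2\Z^2$. Hence the deletion does not change $P$.

After the deletion, $P$ is a product over the orbits of components. The factor of a
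component depends only on the restriction of $\chi$ to its stabilizer. In the second
case of Lemma \ref{components}, $P$ depends on a single monomial. In the first case let
$G^\circ$ be the infinite component, which is reduced by construction. The finite
components contribute a constant, which is positive because it is the square of a
Pfaffian and $P\not\equiv0$. They have even order, so by Lemma \ref{parity} the
orientation of $G^\circ$ is Kasteleyn.
\end{proof}

\section{Singularities of the free energy}\label{free}

\subsection{The critical hypersurface}
Let $G$ be reduced and not essentially bipartite. The sets $\{p_\chi=0\}$ are disjoint
by Theorem \ref{main1}. To show that they are smooth, let $p_\chi(\nu)=0$ and let
$\psi_1,\psi_2$ be a real basis of $\ker K(\chi)$. Up to a common non-zero factor,
\[
\frac{\partial p_\chi}{\partial\nu(e)}=\psi_1(e^-)\psi_2(e^+)-\psi_2(e^-)\psi_1(e^+).
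\]
Suppose that all these derivatives vanish. Consider the subgraph induced on the support
of $X=(\psi_1,\psi_2)$. On each of its components, $X$ takes values in a fixed line. The
flow of any real zero mode is supported on this subgraph, and the flux carried by a
component lies in the span of its stabilizer.

In the first case of Lemma \ref{components}, some non-zero combination of $\psi_1$ and
$\psi_2$ vanishes on the infinite component. It has zero flux, contrary to Corollary
\ref{noflux}. In the second case $\Phi$ takes values in a line, contrary to
\eqref{cone}. So the gradient of $p_\chi$ does not vanish.

\subsection{The logarithmic singularity}
By (K2) for the lattice $n\Z^2$, the partition function $Z_n$ lies between the largest
modulus of the four Pfaffians and twice that number. By \eqref{product}, their squares
are the products of $P$ over the four grids $z^n=\pm1$, $w^n=\pm1$. If $P$ has a real
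node, then one grid contains it and the other three stay at distance at least $\pi/n$
from it. Over the grids which avoid the node, the Riemann sums of $\log P$ converge.
Hence
\[
F=\frac12\int_{\T^2}\log P\,d\chi,
\]
with the normalized Haar measure. This is analytic in $\nu$ wherever $P$ has no zeros on
$\T^2$. By Theorem \ref{main1}, that is the complement of the four hypersurfaces.

Now let $\nu$ vary near a zero of $p=p_\chi$. The function $t\mapsto P(\chi_t)$ is even,
equals $p^2$ at $t=0$, and has a positive definite Hessian there. The analytic Morse
lemma with parameters gives local coordinates $y$ in which $P=p^2+|y|^2$. Fix a small
$\rho>0$. Outside the disc $|y|^2<\rho$ the function $P$ is positive, and the boundary of
this disc moves analytically with $\nu$. So the integral over the complement is analytic.

After integration over the angle, the disc contributes
$\int_0^\rho\log(p^2+u)\,g(u,\nu)\,du$, where $g$ is analytic and positive. Put
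$I(u)=\int_{-p^2}^ug(u',\nu)\,du'$. The function $I(u)/(p^2+u)$ is analytic and positive,
and
\[
\int_0^\rho\log(p^2+u)\,g\,du
=I(\rho)\log(p^2+\rho)-\int_0^\rho\frac{I(u)}{p^2+u}\,du-I(0)\log p^2.
\]
The first two terms are analytic in $\nu$, and $I(0)$ is $p^2$ times a positive analytic
function. This proves Theorem \ref{main2}.

\subsection{The Ising model with couplings of arbitrary signs}
Adding vertices and edges with zero couplings changes $f$ by a constant. So we may assume
that $\mathcal G$ is a simple periodic triangulation of the plane. Following Fisher
\cite{Fis}, replace each vertex of the dual graph by a triangle, and call the result $G$.
The edges of these triangles are \emph{short} and have weight $1$. The edge dual to
$uv$ is \emph{long} and has weight $e^{2\beta J_{uv}}$. All weights are positive, whatever
the signs of the couplings.

A spin configuration determines a perfect matching of $G$, whose long edges are those
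with $\sigma_u=\sigma_v$. On $G/n\Z^2$ this is a two-to-one map onto one of the four
classes in (K2). The other classes correspond in the same way to models in which $O(n)$
couplings have changed sign. Therefore
\[
f(\beta)=F(\nu(\beta))-\beta\sum_{e}J_e,
\]
where the sum is over the edges of $\mathcal G/\Z^2$.

\begin{lem}
The graph $G$ is reduced and is not essentially bipartite.
\end{lem}

\begin{proof}
The long edges form a $\Z^2$-invariant perfect matching. Choose independent uniform spins
on $\mathcal G/n\Z^2$, with $n$ large. The resulting periodic matching contains each long
edge with probability $1/2$ and each short edge with probability $1/4$. So $G$ is reduced.

Suppose that $B$ is as in Definition \ref{essbip}. By Lemma \ref{barrier}, a triangle has
at most one vertex in $B$. Hence there is a component $D$ of $G-B$ for which the finite set
$T$ of triangles with at least two vertices in $D$ is not empty. Since $\mathcal G$ is
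simple, at least three long edges join a triangle in $T$ to a triangle outside $T$.

Let $xy$ be one of them, with $x$ in the triangle from $T$. If $x\notin D$, then both
short edges at $x$ join $D$ to its complement. If $y\in D$, then both short edges at $y$
do. In the remaining case $xy$ itself does. The edges obtained from different long edges
are distinct. So the expected number of edges of the random matching which leave $D$ is at
least $3/2$. By Lemma \ref{barrier} this number is always $1$, a contradiction.
\end{proof}

At $\beta=0$ all weights equal $1$. The perfect matchings of $G/\Z^2$ correspond to the
even subgraphs of the dual of $\mathcal G/\Z^2$, and these are equally distributed among the
four homology classes. By (K2), none of the $p_\chi$ vanishes at $\beta=0$. Each
$p_\chi(\nu(\beta))$ is thus a non-zero linear combination of real exponentials in $\beta$.
It has finitely many real zeros, each of some finite order $k$. Corollary \ref{main3} now
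follows from Theorem \ref{main2}.

\section{Conclusion}\label{conclusion}

Theorem \ref{main1} and Proposition \ref{reduction} leave two kinds of two-dimensional
critical behaviour for periodic planar dimers. One is that of bipartite graphs, described in
\cite{KOS}. The other is the single real node of the critical Ising model. Which of the two
can occur is decided by the graph alone.

In the bipartite case much more is known, namely which curves arise as spectral curves
\cite{KeOk}. Our argument concerns only the unit torus, where $iK$ is Hermitian. We do not
know a description of the spectral curves of general non-bipartite graphs.

Periodicity enters the proof of Theorem \ref{minprinciple} only through a count of orbits.
One may therefore ask for a version with stationary random weights, which would give
information on the zero modes of planar spin glasses. Finally, at a critical point the two
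real zero modes define a map $V\to\R^2$. For ferromagnets this map is the starting point of
Chelkak's s-embeddings \cite{Che}. It would be interesting to use it to study scaling limits
of critical non-bipartite dimers.

\begin{thebibliography}{KSW16}

\bibitem[BoTi10]{BoTi} C.~Boutillier and B.~de Tili\`ere, \emph{The critical $Z$-invariant
Ising model via dimers: the periodic case}, Probab. Theory Related Fields \textbf{147}
(2010), 379--413.

\bibitem[Bri61]{Bri} L.~Brickman, \emph{On the field of values of a matrix}, Proc. Amer.
Math. Soc. \textbf{12} (1961), 61--66.

\bibitem[BFK92]{BFK} D.~Burghelea, L.~Friedlander and T.~Kappeler, \emph{Meyer--Vietoris
type formula for determinants of elliptic differential operators}, J. Funct. Anal.
\textbf{107} (1992), 34--65.

\bibitem[Che20]{Che} D.~Chelkak, \emph{Ising model and s-embeddings of planar graphs},
arXiv:2006.14559.

\bibitem[CiDu13]{CiDu} D.~Cimasoni and H.~Duminil-Copin, \emph{The critical temperature for
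the Ising model on planar doubly periodic graphs}, Electron. J. Probab. \textbf{18} (2013),
no.~44.

\bibitem[CiRe07]{CiRe} D.~Cimasoni and N.~Reshetikhin, \emph{Dimers on surface graphs and
spin structures.~I}, Comm. Math. Phys. \textbf{275} (2007), 187--208.

\bibitem[Fis66]{Fis} M.~E. Fisher, \emph{On the dimer solution of planar Ising models},
J. Math. Phys. \textbf{7} (1966), 1776--1781.

\bibitem[GGT06]{GGT} S.~Gortler, C.~Gotsman and D.~Thurston, \emph{Discrete one-forms on
meshes and applications to 3D mesh parameterization}, Comput. Aided Geom. Design
\textbf{23} (2006), 83--112.

\bibitem[Hay68]{Hay} E.~V. Haynsworth, \emph{Determination of the inertia of a partitioned
Hermitian matrix}, Linear Algebra Appl. \textbf{1} (1968), 73--81.

\bibitem[Kas67]{Kas} P.~W. Kasteleyn, \emph{Graph theory and crystal physics}, in: Graph
Theory and Theoretical Physics, Academic Press, London, 1967, pp.~43--110.

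\bibitem[KeOk06]{KeOk} R.~Kenyon and A.~Okounkov, \emph{Planar dimers and Harnack curves},
Duke Math. J. \textbf{131} (2006), 499--524.

\bibitem[KOS06]{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield, \emph{Dimers and amoebae},
Ann. of Math. \textbf{163} (2006), 1019--1056.

\bibitem[KSW16]{KSW} R.~Kenyon, N.~Sun and D.~B. Wilson, \emph{On the asymptotics of dimers
on tori}, Probab. Theory Related Fields \textbf{166} (2016), 971--1023.

\bibitem[Li12]{Li12} Z.~Li, \emph{Critical temperature of periodic Ising models}, Comm. Math.
Phys. \textbf{315} (2012), 337--381.

\bibitem[Li14]{Li14} Z.~Li, \emph{Spectral curves of periodic Fisher graphs}, J. Math. Phys.
\textbf{55} (2014), 123301.

\bibitem[LoPl86]{LoPl} L.~Lov\'asz and M.~D. Plummer, \emph{Matching Theory}, North-Holland,
Amsterdam, 1986.

\bibitem[MiRu01]{MiRu} G.~Mikhalkin and H.~Rullg{\aa}rd, \emph{Amoebas of maximal area},
Internat. Math. Res. Notices (2001), no.~9, 441--451.

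\bibitem[ReVe15]{ReVe} N.~Reshetikhin and B.~Vertman, \emph{Combinatorial quantum field
theory and gluing formula for determinants}, Lett. Math. Phys. \textbf{105} (2015), 309--340.

\bibitem[Smi10]{Smi} S.~Smirnov, \emph{Conformal invariance in random cluster models. I.
Holomorphic fermions in the Ising model}, Ann. of Math. \textbf{172} (2010), 1435--1467.

\bibitem[VLO66]{VLO} V.~G. Vaks, A.~I. Larkin and Yu.~N. Ovchinnikov, \emph{Ising model with
interaction between nonnearest neighbors}, Soviet Phys. JETP \textbf{22} (1966), 820--826.

\end{thebibliography}
\end{document}
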